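\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{defn}{Definition}[section]
\newtheorem{teo}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rems}[defn]{Remarks}

\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{\bf Geodesic connectedness of punctured domains:\\ secure Riemannian manifolds are flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about geodesics joining two given points in the domains $\D=\M\setminus S$, where $S$ is a finite subset of a complete Riemannian manifold $(\M,\la\cdot,\cdot\ra)$. We prove that, if $\M$ has finite volume and is not flat, then some pair of points remains joined by a geodesic in every such domain containing it. For compact $\M$ this is the finite blocking conjecture of Lafont and Schmidt \cite{LS} and of Burns and Gutkin \cite{BG}. Through the Jacobi metric, it also applies to trajectories of prescribed energy of a Lagrangian system.

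Geodesic connectedness of an incomplete domain is usually deduced from convexity. Gordon \cite{Go} used a proper convex function. Bartolo, Germinario and S\'anchez \cite{BGS} allowed singular boundaries with a controlled loss of convexity, and found infinitely many connecting geodesics when the domain is not contractible. A punctured domain is never convex, so these results do not apply to it. On the other hand, two points of a compact manifold are joined by infinitely many geodesics \cite{Se}. The question is whether finitely many punctures can destroy all of them.

Throughout, $\M$ is connected, has no boundary and has dimension $n\ge2$, and smooth means $C^\infty$. A {\em segment} is a unit speed geodesic defined on a compact interval of positive length.

\begin{defn}[Security]
A pair $(x,y)\in\M\times\M$, possibly with $x=y$, is secure if some finite set $S\subset\M\setminus\{x,y\}$ meets every segment from $x$ to $y$. The manifold is secure if all its pairs are secure.
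\end{defn}

Compact flat manifolds are secure, and Gutkin and Schroeder \cite{GS} showed that they are the only secure compact locally symmetric spaces. The conjecture says that there are no other compact examples. It was verified in \cite{BG,LS} for nonpositive curvature, and in \cite{BG} for manifolds without conjugate points when the cardinality of $S$ is bounded independently of the pair. Bangert and Gutkin \cite{BaG} proved it for surfaces of positive genus, and Gerber and Ku \cite{GK} showed that generic metrics are not secure. To our knowledge it was open even for metrics on the $2$--sphere and on the $3$--torus. Our main result is the following.

\begin{teo}\label{main}
A complete Riemannian manifold of finite volume is secure if and only if it is flat. In that case it is compact.
\end{teo}

\begin{rems}
{\em (1) Nothing is assumed about curvature, conjugate points or topology, and no bound is imposed on the cardinality of $S$.

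(2) If $(x,y)$ is not secure, then every domain $\M\setminus S$ containing $x$ and $y$ contains connecting segments with infinitely many different images. Otherwise we could block them by adding to $S$ one point of each image.

(3) Neither the pairs with $x=y$ nor the hypothesis on the volume can be omitted; see Section \ref{appl}.}
\end{rems}

The proof rests on two results. The first says that the blocking points can be chosen to depend smoothly on the pair. Let $\pi:S\M\to\M$ be the unit tangent bundle and $\varphi_t$ the geodesic flow. We identify a segment with $(v,L)\in S\M\times(0,\infty)$, where $v$ is its initial vector and $L$ its length. Open subsets of $\M\times\M$ are understood to be nonempty.

\begin{defn}[Branches]
A branch over an open set $U\subset\M\times\M$ is a smooth family of segments $\gamma_{xy}$ from $x$ to $y$, $(x,y)\in U$. It carries a smooth map $b:U\to\M$ if $b(x,y)=\gamma_{xy}(m)$ for an interior time $m$ which depends smoothly on $(x,y)$. The map $b$ is regular if its two partial differentials $\partial_xb$ and $\partial_yb$ are everywhere invertible.
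\end{defn}

A branch is a section of the endpoint map, which acts between manifolds of dimension $2n$. Hence its members are nonconjugate and fill an open set of segments. Conversely, each nonconjugate segment belongs to a locally unique branch.

\begin{teo}\label{smooth}
Let $\M$ be complete and secure. Every open subset of $\M\times\M$ contains an open set $U$ on which there are
\begin{itemize}
\item[(i)] finitely many branches, called exceptional, and
\item[(ii)] finitely many pairs $(b,\hat b)$ of regular maps, where $\hat b(x,y)=\beta(x,b(x,y))$ for some regular map $\beta$,
\end{itemize}
with the following property. Each branch over an open subset of $U$, after restriction to a suitable smaller open set, either agrees with an exceptional branch or carries both maps of one of the pairs.
\end{teo}

The second result describes the directions in which geodesics come back close to themselves.

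\begin{defn}[The orbit relation]
The points $(v,\varphi_tv)\in S\M\times S\M$ are called orbit points. Let $Y$ be the closure of the set of orbit points with $t>0$. For $z\in Y$, let $\tau_z$ be the intersection of the kernels of $df_z$, over all smooth functions $f$ defined near $z$ which vanish on $Y$.
\end{defn}

If the volume is finite, $Y$ contains the diagonal by Poincar\'e recurrence. Normal Jacobi fields along the geodesic $\gamma_v$ with initial vector $v$ are tangent vectors to $S\M$ at $v$, and we put
$$
E_v=\{J:\ (0,J)\in\tau_{(v,v)}\},\qquad O_d=\mbox{interior of }\{v:\dim E_v=d\}.
$$

\begin{teo}\label{flats}
Let $\M$ be complete, secure and of finite volume, and let $v\in O_d$. Then every $e\in E_v$ is parallel. Moreover, the space $\hat F_v=\R v\oplus\{e(0):e\in E_v\}$ satisfies $\hat F_{v'}=\hat F_v$ for all unit vectors $v'\in\hat F_v$ close to $v$.
\end{teo}

Theorem \ref{smooth} is proved in Section \ref{s2}, and Theorems \ref{flats} and \ref{main} in Section \ref{s3}. The smooth blocking maps impose differential identities on the fields of $E_v$, but only along certain segments, which may be very long. The main step is to transfer these identities to arbitrarily short segments, where they can be expanded in powers of the length. This places the geodesics of $O_d$ in flats of dimension $d+1$. Recurrence then produces closed geodesics in these flats, and unless $d+1=n$ there are too many of them through one point to be blocked.

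Several ideas come from earlier work. Cutting geodesics at their blocking points and iterating is the basic device of \cite{BG,LS}. Families of geodesics without triple points are used in \cite{GK}. Tangent spaces to closed sets, such as $\tau_z$, go back to Glaeser \cite{Gl}. The passage from Jacobi fields to flats is modelled on \cite{BBE}, although no sign of the curvature is available here.

Section \ref{appl} contains (a) examples concerning the hypotheses and (b) the application to Lagrangian systems.

\section{Proof of Theorem \ref{smooth}}\label{s2}

In this section $\M$ is complete and secure.

\begin{lem}\label{finite}
Two points of $\M$, distinct or not, are joined by only finitely many segments of length at most $L$, for every $L$.
\end{lem}

\pf Fix $x$. Suppose that for some $L$ there are infinitely many segments of length at most $L$ from $x$ to a single point, and let $L_0$ be the infimum of such $L$. Let $\iota\in(0,1)$ be a lower bound for the injectivity radius on the closed ball of radius $L_0+1$ about $x$. Choose $y$ joined to $x$ by infinitely many segments of length at most $L_0+\iota/2$.

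A geodesic meets a given point at a discrete set of times. So we may assume that these segments have pairwise distinct initial vectors and pairwise distinct final vectors. By security, we may also assume that they all pass through one point $b\ne x,y$. Cut them at $b$. The final arcs are distinct, so at most one of them is shorter than $\iota$. This leaves infinitely many segments from $x$ to $b$ of length at most $L_0-\iota/2$, a contradiction. \qed

Call $(x,y)$ {\em plain} if $x\ne y$ and every complete geodesic through both points meets each of them at just one time. By Lemma \ref{finite}, only countably many complete geodesics pass twice through a given point, and their union is a null set. By Fubini's theorem almost every pair is plain. A segment joining a plain pair meets $x$ and $y$ only at its ends. Two different such segments are nowhere tangent, since otherwise they would lie on the same complete geodesic.

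\medskip
\noindent{\bf Proof of Theorem \ref{smooth}.} We shrink $U$ finitely many times without changing its name.

{\em Step 1: finitely many smooth maps suffice.} Call a finite family of branches over $U$ {\em free} if, at each $(x,y)\in U$, its members are distinct and no point of $\M\setminus\{x,y\}$ lies on three of them. Start with the empty family and add one branch at a time, for as long as this can be done over some smaller open set. At each stage choose the new open set with compact closure in the previous one. If the process did not stop, a pair in the intersection of these sets would be joined by infinitely many segments, at most two of them through any third point. That pair would not be secure. So we reach a free family $\gamma^1,\dots,\gamma^k$ over $U$ which cannot be enlarged over any open subset of $U$.

Choose a plain pair in $U$. At this pair, for $i\ne j$, the equation $\gamma^i(\sigma)=\gamma^j(\sigma')$ has finitely many solutions. Each is a nondegenerate minimum of $\mathrm{dist}^2(\gamma^i(\sigma),\gamma^j(\sigma'))$, because the segments are not tangent. These minima continue smoothly to nearby pairs, and every solution at a nearby pair is one of them. The two minima at the ends give the points $x$ and $y$. The others define finitely many smooth maps $b=\gamma^i(\sigma):U\to\M$ with $b(x,y)\neq x,y$. Add to this list the midpoints of the $\gamma^i$.

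Let $\gamma$ be a branch over an open set $U'\subset U$. If it agrees with some $\gamma^i$ at one pair, it does so nearby and carries the midpoint. Otherwise, by maximality, the finitely many closed sets $\{(x,y)\in U':b(x,y)\in\gamma_{xy}\}$ have dense union, so one of them has an interior point. Near that pair, $b(x,y)$ lies on one of finitely many short embedded arcs of $\gamma_{xy}$, and over a smaller open set it always lies on the same arc. Thus some restriction of $\gamma$ carries one of the maps $b$.

{\em Step 2: regularity.} Call a property of branches, inherited by restrictions, {\em thin} if any two branches which have it over the same open set coincide. If some branch over an open subset of $U$ has a given thin property, we replace $U$ by that subset and declare the branch exceptional. From then on, every branch with that property is a restriction of it.

Shrink $U$ so that the partial differentials of each $b$ have constant rank. We claim that carrying a nonregular $b$ is a thin property. Suppose, say, that $\partial_xb$ is singular, and that two branches which carry $b$ differ at some pair. We may take this pair $(x,y)$ to be plain. There is a curve $x(\lambda)$ through $x$ with $x'(0)\ne0$ along which $b(x(\lambda),y)$ is constant. By Lemma \ref{finite}, in each of the two branches the arc from this fixed point to $y$ does not depend on $\lambda$. So $x(\lambda)$ moves along both geodesics, and they are tangent at $x$. This contradiction proves the claim. Hence all nonregular maps can be discarded, at the cost of finitely many exceptional branches.

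{\em Step 3: the second map.} For each regular $b$, shrink $U$ so that $(x,y)\mapsto(x,b(x,y))$ is a diffeomorphism onto an open set on which Steps 1 and 2 have been carried out. If $\gamma$ carries $b$, its arcs from $x$ to $b(x,y)$ form a branch. After restriction, this branch either carries a regular map $\beta$ or is exceptional. In the first case $\gamma$ carries $\hat b(x,y)=\beta(x,b(x,y))$. The second case gives finitely many thin properties, since two branches with the same initial arc are tangent at $x$. Finally, discard the nonregular maps $\hat b$ as in Step 2. \qed

\section{Proof of Theorems \ref{flats} and \ref{main}}\label{s3}

From now on $\M$ is complete, secure and of finite volume. Along a complete geodesic $\gamma$, the normal Jacobi fields form a symplectic space, with
$$\omega(J,K)=\la J',K\ra-\la J,K'\ra,$$
and $\Lambda_t=\{J:J(t)=0\}$ is a Lagrangian subspace. Let $X$ be the generator of $\varphi_t$. We write a tangent vector to $S\M$ at $\dot\gamma(t)$ as $aX+J$. Its horizontal part is $a\dot\gamma(t)+J(t)$ and its vertical part is $J'(t)$. In this notation $d\varphi_t$ is the identity.

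Two facts follow at once from the definition of $\tau$. Velocities of smooth curves in $Y$ belong to $\tau$. Also, if a smooth map sends a neighbourhood of $z$ in $Y$ into $Y$, then its differential sends $\tau_z$ into $\tau$.

\begin{lem}\label{envelope}
\begin{itemize}
\item[(i)] $Y$ contains all orbit points and is invariant under every $\varphi_s\times\varphi_t$. The space $E=E_{\dot\gamma(t)}$ does not depend on $t$, and at an orbit point $z$ of $\gamma$
\begin{equation}\label{tau}
\tau_z=\{(aX+J,\ a'X+J+e):\ a,a'\in\R,\ J\mbox{ normal Jacobi},\ e\in E\}.
\end{equation}
\item[(ii)] The sets $O_d$ are invariant, their union is dense, and $E$ is a smooth bundle on each $O_d$. Near an orbit point $(v,\varphi_tv)$ with $v\in O_d$, the set $Y$ lies in a submanifold $\Z$ such that $T_z\Z=\tau_z$ at all nearby orbit points $z$.
\item[(iii)] $E_v\ne0$ for every $v$.
\end{itemize}
\end{lem}

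\pf (i) Almost every $v$ is recurrent. For such $v$ and any real $t$, the point $(v,\varphi_tv)$ is a limit of points $(v,\varphi_{t+T}v)$ with $T\to\infty$. So $Y$ is the closure of the invariant set of all orbit points. The space $\tau_{(v,v)}$ contains $(0,X)$ and the tangent space of the diagonal. This gives (\ref{tau}) on the diagonal, and invariance gives the rest.

(ii) Choose functions which vanish on $Y$ and whose differentials form a basis of the annihilator of $\tau_z$, and let $\Z$ be their common zero set. Then $\tau\subset T\Z$ at nearby points of $Y$. Hence $\dim E_v$ is upper semicontinuous, and so it is locally constant on a dense open set. Over $O_d$, the spaces $\tau$ and $T\Z$ both have dimension $2n+d$ at orbit points, so they agree. Applying this along the diagonal shows that $E$ is smooth.

(iii) If $E_v=0$, then near $(v,v)$ the set $Y$ is the $2n$--dimensional manifold of the points $(v',\varphi_tv')$ with $t$ small. Thus every recurrent vector near $v$ is periodic. By Fubini's theorem some point lies on uncountably many closed geodesics, contrary to Lemma \ref{finite}. \qed

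Let $U$ be as in Theorem \ref{smooth}, and suppose that $\gamma|_{[s,t]}$ belongs to a branch which carries one of the pairs $(b,\hat b)$. When $s$ and $t$ vary slightly,
$$b(\gamma(s),\gamma(t))=\gamma(m(s,t))$$
with $m$ smooth; define $\hat m$ in the same way from $\hat b$. Subscripts $s,t$ on such functions will denote partial derivatives. Put $A=\partial_xb$, $B=\partial_yb$, $C=B^{-1}A$, and let $v,u,w$ be the velocities of $\gamma$ at $s,m,t$. Differentiation within the branch gives
\begin{equation}\label{AB}
Av=m_su,\qquad Bw=m_tu,\qquad J(m)=(AJ(s)+BJ(t))^\perp
\end{equation}
for every normal Jacobi field $J$. In particular $m_s,m_t\ne0$.

The {\em type} of the segment consists of $U$, the pair $(b,\hat b)$ and the signs of $m_s,m_t,\hat m_s,\hat m_t$. A segment is {\em good} if it has a type such that, near its orbit point $(v,w)$, the orbit points of the segments of that type are dense in $Y$. This is an open condition.

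\begin{lem}\label{good}
There is a dense open subset $Y^\circ$ of $Y$ such that the good segments are dense among the segments whose orbit point lies in $Y^\circ$.
\end{lem}

\pf Let $Y_U$ be the part of $Y$ over $U$. For each of the finitely many types over $U$, take the closure in $Y_U$ of the corresponding set of orbit points. By Theorem \ref{smooth}, these closed sets cover $Y_U$ together with the sets of orbit points of the exceptional branches. The latter are closed submanifolds of dimension $2n$, so they are nowhere dense in $Y_U$ by Lemma \ref{envelope}(iii). Remove them from $Y_U$, as well as the boundaries in $Y_U$ of the former sets. What is left is open and dense in $Y_U$, and has the required property by Theorem \ref{smooth}.

Let $Y^\circ$ be the union of these sets over all $U$. It is dense because the sets $U$ have dense union and the nonconjugate segments are dense. \qed

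For a nonconjugate segment $\gamma|_{[s,t]}$, let $P=P(s,t)$ be the projection onto $\Lambda_s$ along $\Lambda_t$, and put
$$pe=(Pe)'(s),\qquad qe=(Pe-e)'(t).$$
By (\ref{tau}), the vectors of $\tau_{(v,w)}$ which move neither endpoint are the $(Pe,Pe-e)$ with $e\in E$. Their vertical parts are $(pe,qe)$, and these determine $e$. Differentiating $Pe\in\Lambda_s$ and $Pe-e\in\Lambda_t$ gives
\begin{equation}\label{dP}
P_te\in\Lambda_s,\quad P_se\in\Lambda_t,\quad (P_se)(s)=-pe,\quad (P_te)(t)=-qe.
\end{equation}
Evaluating $\omega$ at the time $s$ or $t$, we obtain
\begin{equation}\label{om}
\begin{gathered}
\omega(e,P_sf)=\omega(Pe,P_sf)=-\la pe,pf\ra,\qquad \omega(e,P_tf)=\la qe,qf\ra,\\
\omega(P_se,K)=\la pe,K'(s)\ra\quad\mbox{for }K\in\Lambda_s .
\end{gathered}
\end{equation}

\begin{lem}\label{lemR}
Let $\gamma|_{[s,t]}$ be good. There is a linear map $R:E\to E$, constant when $s$ and $t$ vary slightly, such that $(P-R)E\subset\Lambda_m$. If $\rho e=((P-R)e)'(m)$, then for $e\in E$
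\begin{equation}\label{rho}
m_s\,\rho e=(Ape)^\perp,\qquad m_t\,\rho e=(Bqe)^\perp,\qquad (Re)(m)=(Be(t))^\perp .
\end{equation}
The maps $p,q,\rho$ are injective on $E$, and $E\cap\Lambda_s=E\cap\Lambda_t=0$. The same holds with $\hat b$ in place of $b$.
\end{lem}

\pf Define $\Psi(v,w)=\pm Av/|Av|$, a unit vector at $b(\pi v,\pi w)$, with the sign given by the type. At the orbit points of that type we have $\Psi=u$. By density, on all of $Y$ near the given orbit point,
$$(v,\Psi(v,w))\in Y,\qquad \Psi(v,w)=\pm Bw/|Bw| .$$
The first relation and (\ref{tau}) show that $d\Psi(0,e)\equiv Re$ modulo $X$, for a linear map $R:E\to E$. Variations within the branch give $d\Psi(J,J)\equiv J$. Hence $d\Psi(Pe,Pe-e)\equiv(P-R)e$. The vector $(Pe,Pe-e)$ moves neither endpoint, so it does not move $b$, and therefore $(P-R)e\in\Lambda_m$.

Computing the vertical part from the two expressions for $\Psi$ gives the first two formulas in (\ref{rho}). The third is (\ref{AB}) for $J=Pe$. By the first two, $pe$, $qe$ and $\rho e$ vanish simultaneously, which happens only for $e=0$. If $e\in\Lambda_t$ then $pe=0$, and if $e\in\Lambda_s$ then $qe=0$. So $E\cap\Lambda_s=E\cap\L_t$ is trivial in both cases, that is, $E$ meets $\Lambda_s$ and $\Lambda_t$ only in $0$. By the third formula, $R$ is invertible and $E\cap\Lambda_m=0$. In particular $R$ is smooth in $(s,t)$.

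Differentiating $((P-R)e)(m)=0$ in $t$ gives
$$(P_te)(m)-(R_te)(m)+m_t\rho e=0 .$$
By (\ref{AB}), (\ref{dP}) and (\ref{rho}), the first term is $-(Bqe)^\perp=-m_t\rho e$. Thus $R_t=0$, and similarly $R_s=0$. \qed

Fix a basis $e_1,\dots,e_d$ of $E$, and regard $p,q,\rho$ as maps defined on $\R^d$. Put
$$G_0=p^*p,\qquad G_1=q^*q,\qquad G=\rho^*\rho,\qquad H_{ij}=\omega(Pe_j,e_i)=\la pe_j,e_i(s)\ra .$$
For every nonconjugate segment, the definition of $P$ and (\ref{om}) give
\begin{equation}\label{H}
H_{ij}-H_{ji}=\omega(e_j,e_i),\qquad H_t=-G_1 .
\end{equation}

\begin{lem}\label{ident}
For a good segment the following hold.
\begin{itemize}
\item[(i)] $G_0(1-R)=m_sG$ and $G_1R=m_tG$. In particular, $G_1^{-1}G_0$ is a scalar function of $(s,t)$ times a constant matrix.
\item[(ii)] $H^TG_1^{-1}G_0$ and $p^*p_t$ are symmetric.
\item[(iii)] If $\ell=\frac1d\log(\det G_0/\det G_1)$, then for every $e\in E$ the vector $\psi=pe$ satisfies
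\begin{equation}\label{star}
\la\psi,\psi_{tt}\ra+\ell_t\la\psi,\psi_t\ra=2|\psi_t|^2 .
\end{equation}
\end{itemize}
\end{lem}

\pf (i) Let $K=(P-R)e$ and $\tilde K=(P-R)f$. Both vanish at $m$, so $\omega(K,\tilde K_s)=-m_s\la\rho e,\rho f\ra$ and $\omega(K,\tilde K_t)=-m_t\la\rho e,\rho f\ra$. Since $R$ is constant, (\ref{dP}) and (\ref{om}) show that these numbers also equal $-\la p(1-R)e,pf\ra$ and $-\la qRe,qf\ra$. This proves the two formulas. Writing $c=-m_s/m_t$, we get
$$G_1^{-1}G_0=-c\,R(1-R)^{-1},\qquad \ell=\log|c|+\mbox{const}.$$

(ii) Let $h(e,f)=\omega(Pe,f)$, so that $\omega(e,f)=h(e,f)-h(f,e)$. Expanding $\omega(K,\tilde K)=0$ shows that $h((1-R)e,Rf)$ is symmetric in $e$ and $f$. Hence so is $h(e,R(1-R)^{-1}f)$, which is the first assertion.

The operator $D=\partial_s+c\,\partial_t$ satisfies $Dm=0$. So $DPe=DK$ and $D^2Pe=D^2K$ lie in $\Lambda_m$. By (\ref{dP}) and (\ref{om}),
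$$0=\omega(DPe,DPf)=c\,(\la pe,p_tf\ra-\la pf,p_te\ra).$$

(iii) Put $J=Pe$ and expand $\omega(DJ,D^2J)=0$. We have $Dc=c\ell_s+c^2\ell_t$, while $J_s,J_{ss}\in\Lambda_t$ and $J_t,J_{tt}\in\Lambda_s$. After division by $c$ the result is $\alpha_0+c\,\alpha_1=0$, where
\begin{align*}
\alpha_0&=\ell_s\,\omega(J_s,J_t)+2\omega(J_s,J_{st})+\omega(J_t,J_{ss}),\\
\alpha_1&=\ell_t\,\omega(J_s,J_t)+\omega(J_s,J_{tt})+2\omega(J_t,J_{st}).
\end{align*}
These quantities do not involve $b$. So we also have $\alpha_0+\hat c\,\alpha_1=0$ with $\hat c=-\hat m_s/\hat m_t$. Since $\gamma(\hat m)=\beta(\gamma(s),\gamma(m))$ and $\beta$ is regular, $D\hat m\ne0$. Thus $\hat c\ne c$, and $\alpha_1=0$.

By (\ref{om}), $\omega(J_s,J_t)=\la\psi,\psi_t\ra$ and $\omega(J_s,J_{tt})=\la\psi,\psi_{tt}\ra$. Differentiating $J_t(s)=0$ in $s$ gives $J_{st}(s)=-\psi_t$, so $\omega(J_t,J_{st})=-|\psi_t|^2$. This proves (\ref{star}). \qed

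We now transfer these identities to short segments. Let $O'_d$ be the set of $v\in O_d$ with $E_v\cap\Lambda_0=0$. It is open, and it is dense in $O_d$ by Lemmas \ref{good} and \ref{lemR}.

\begin{prop}\label{parallel}
On $O_d$ the space $E_v$ is isotropic, and
$$F_v=\mbox{\rm span}\{e(0),e'(0):e\in E_v\}$$
is a smooth bundle of rank $d$ which is parallel along geodesics.
\end{prop}

\pf Fix $v\in O'_d$ and a smooth frame $e_1,\dots,e_d$ of $E$ near $v$. We take $s=0$ and write a prime for $\partial_t$.

{\em Step 1: quantities which depend only on the orbit point.} In a parallel frame along $\gamma_v$, the maps $tp$ and $tq$ are smooth up to $t=0$, and
\begin{equation}\label{taylor}
t\,pe=e(t)+O(t^2),\qquad t\,qe=e(0)+O(t).
\end{equation}
So $tH$ is smooth and invertible on some interval $[0,\varepsilon]$. The maps $V_0=pH^{-1}$ and $V_1=qH^{-1}$ are smooth and injective there, and $V_0(0)=V_1(0)$ has range $\mbox{span}\{e_i(0)\}$.

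Fix $t_0\in(0,\varepsilon)$, and let $\Z$ be the submanifold of Lemma \ref{envelope} at $z_0=(v,\varphi_{t_0}v)$. At $z_0$ the projection $\Z\to\M\times\M$ is a submersion. Its kernel consists of pairs $(\xi_0,\xi_1)$ of vertical vectors, and is mapped isomorphically onto $\R^d$ by $(\xi_0,\xi_1)\mapsto(\la\xi_0,e_i(0)\ra)_i$. Both facts persist on $\Z$ near $z_0$. Writing the inverse isomorphism as $a\mapsto(V_0a,V_1a)$, we extend $V_0$ and $V_1$ smoothly to $\Z$. Put
$$\Gamma_i=V_i^*V_i,\qquad N=\Gamma_1^{-1}\Gamma_0,\qquad \nu=\frac{\mathrm{tr}\,N}{(\det N)^{1/d}} .$$
These are smooth functions on $\Z$. Their $t$--derivatives are therefore continuous functions of the orbit point.

For {\em any} nonconjugate segment with orbit point near $z_0$, whatever its length, we have $p=V_0H$ and $q=V_1H$, and $H$ is invertible. Hence
\begin{equation}\label{ric}
H'=-H^T\Gamma_1H,\qquad G_1^{-1}G_0=H^{-1}NH,\qquad \ell=\tfrac1d\log\det N .
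\end{equation}
If the segment is good, Lemma \ref{ident} gives:
\begin{itemize}
\item[(a)] $\nu'=0$;
\item[(b)] $N^{-1}H$ and $V_0^*V_0'-\Gamma_0H^T\Gamma_1$ are symmetric;
\item[(c)] (\ref{star}) holds for $\psi=V_0a$, for every solution $a(t)$ of $a'=-H^T\Gamma_1a$.
\end{itemize}
In (c) we have put $a=He$. After eliminating $a'$, $a''$ and $H'$, all these conditions are polynomial in $H$, with coefficients continuous in the orbit point.

{\em Step 2: a bound for $H$.} Let $\delta>0$ be small. By Lemma \ref{good} and the invariance of $Y$, there are segments $(v_k,L_k)$ whose orbit points tend to $z_0$ and such that the $n$ segments $(v_k,L_k+j\delta)$, $0\le j\le n-1$, are all good.

By the Morse index theorem, an interval of times which contains no conjugate pair contains at most $n-1$ times conjugate to $0$. So, along a subsequence, there is a fixed $j$ such that no time at distance less than $\delta/2$ from $L_k+j\delta$ is conjugate to $0$ along $\gamma_{v_k}$. On this interval $\Gamma_1\ge\kappa$, with $\kappa>0$ independent of $k$. For a constant unit vector $\xi\in\R^d$, the function $f=\xi^TH\xi$ is smooth on the interval and satisfies $f'\le-\kappa f^2$ by (\ref{ric}). Hence $|f|\le2/(\kappa\delta)$ at the centre. The antisymmetric part of $H$ is bounded by (\ref{H}).

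Thus a subsequence of the matrices $H$ of the segments $(v_k,L_k+j\delta)$ converges to some $H_\infty$. Its antisymmetric part is given by (\ref{H}) at $v$. Conditions (a)--(c) hold for the short segment $(v,t_0+j\delta)$, with $H_\infty$ in place of $H$. As $t_0$ and $\delta$ are arbitrary, this happens for a dense set of $t\in(0,\varepsilon)$.

{\em Step 3: expansion at $t=0$.} By (a) and $N(0)=1$, we have $\nu=d$ on $[0,\varepsilon]$. The matrix $N$ is diagonalizable with positive eigenvalues, and their arithmetic and geometric means agree. So $\Gamma_1=\lambda\Gamma_0$ for a smooth function $\lambda>0$, and $\ell'=-\lambda'/\lambda$. Now (b) shows that $H_\infty$ is symmetric, so $E_v$ is isotropic. It then also shows that $V_0^*V_0'$ is symmetric, so $\Gamma_0'=2V_0^*V_0'$.

Write $V=V_0$. In (c) we have $a'=-H_\infty\Gamma_1a$ and $a''=-H_\infty(2\Gamma_1a'+\Gamma_1'a)$. Therefore
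$$\la Va,Va''\ra=\frac1\lambda\,(a')^T(2\Gamma_1a'+\Gamma_1'a)=2|Va'|^2+\frac{\lambda'}{\lambda}\la Va,Va'\ra+2\la Va',V'a\ra .$$
Insert this in (\ref{star}) and use $\la Va,V'a'\ra=\la V'a,Va'\ra$. All the terms containing $a'$ cancel, and we are left with
$$\Big\la Va,\ V''a-\frac{\lambda'}{\lambda}V'a\Big\ra=2|V'a|^2\qquad\mbox{for all }a\in\R^d .$$
This no longer involves $H_\infty$, and by continuity it holds at $t=0$.

For constant $a$, the numbers $\la V(t)a,e_i(0)\ra$ are constant. So the ranges of $V'$ and $V''$ are orthogonal to the range of $V(0)$, and the left side vanishes at $t=0$. Thus $V'(0)=0$. Differentiating $tp=V\cdot(tH)$ at $0$ and using (\ref{taylor}), we find that $e'(0)\in\mbox{span}\{e_i(0)\}$ for every $e\in E_v$.

We have proved the proposition on $O_d'$. By density, $E_v$ is isotropic and $\dim F_v\le d$ on all of $O_d$. An isotropic subspace of $F_v\oplus F_v$ has dimension at most $\dim F_v$, so $\dim F_v=d$. Hence $F$ is smooth on $O_d$, and it is parallel along geodesics by continuity. \qed

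By the Jacobi equation for the fields of $E$, the curvature operator along $\gamma_v$ preserves $F$ on $O_d'$, hence on $O_d$. Being symmetric, it also preserves the orthogonal complement. So each normal Jacobi field splits into a Jacobi field with values in $F$ and one orthogonal to $F$, and $P$ respects this splitting. In particular,
\begin{equation}\label{pE}
pE=F_v,\qquad qE=F_w\qquad\mbox{for good segments in }O_d .
\end{equation}
Until the proof of Theorem \ref{flats} is complete, $\hat F_v$ will denote $\R v\oplus F_v$.

\begin{lem}\label{frob}
If $v\in O_d$, then $\hat F_{v'}=\hat F_v$ for all unit vectors $v'\in\hat F_v$ close to $v$.
\end{lem}

\pf Let $\mathcal F$ be the distribution on $O_d$ spanned by $X$ and the Jacobi fields with values in $F$. It is invariant under the flow, has rank $2d+1$ and contains $\R X\oplus E$. We show that it is integrable.

Let $\theta$ be a local $1$--form which vanishes on $\mathcal F$. Take $\Z$ at $(v,v)$, with its two projections $\mathrm{pr}_1,\mathrm{pr}_2$ to $S\M$, and put $\Theta=\mathrm{pr}_2^*\theta$. The map $\mathrm{pr}_1$ is a submersion. Let $W_1$ be a vector field on $\Z$ tangent to its fibres, and let $W_2$ be a lift under $\mathrm{pr}_1$ of a section of $\mathcal F$. Then $[W_1,W_2]$ is tangent to the fibres as well.

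By (\ref{tau}), $\Theta$ annihilates these three fields at orbit points, hence on $Y$. Since $T_{(v,v)}\Z=\tau_{(v,v)}$, the functions $\Theta(W_1)$ and $\Theta(W_2)$ have zero differential at $(v,v)$. So $d\Theta(W_1,W_2)=0$ there, which means that
$$d\theta(\R X\oplus E,\ \mathcal F)=0 .$$

On $O_d'$, the distribution $\mathcal F$ is the sum of $\R X\oplus E$ and its own vertical subbundle, and brackets of vertical fields are vertical. So every value of the Frobenius tensor of $\mathcal F$ is represented by a vertical vector, on $O_d'$ and by continuity on $O_d$. Identify $TS\M/\mathcal F$ with the normal Jacobi fields orthogonal to $F$. The tensor is invariant under the flow, so each of its values is a Jacobi field vanishing at all times. Thus $\mathcal F$ is integrable.

On a leaf, $\pi$ has constant rank $d+1$. A small piece of the leaf through $v$ therefore projects onto a submanifold whose tangent space at $\pi v'$ is $\hat F_{v'}$, for every $v'$ in that piece. The fibre over $\pi v$ is a $d$--dimensional submanifold of the unit sphere of $\hat F_v$, so it is open in that sphere. \qed

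\noindent{\bf Proof of Theorem \ref{flats}.} Consider a good segment with orbit point $(v,w)$, $v\in O_d$, and endpoints $x,y$. Lemma \ref{ident}(i) gives
\begin{equation}\label{sum}
m_sG_0^{-1}+m_tG_1^{-1}=G^{-1}.
\end{equation}
On $\hat F_v$ consider the positive definite quadratic forms
$$Q_0(\xi)=|\xi|^2,\qquad Q_1(\xi)=|C\xi|^2,\qquad Q(\xi)=|A\xi|^2,$$
and denote the dual forms by a star. By (\ref{pE}), $p$ identifies $E$ with $\hat F_v/\R v$. By (\ref{AB}) and (\ref{rho}), $G$ then becomes the quotient form of $Q$ divided by $Q(v)$. The forms $G_0$ and $G_1$ arise in the same way from $Q_0$ and $Q_1$. Also $m_s^2=Q(v)/Q_0(v)$ and $m_t^2=Q(v)/Q_1(v)$. So (\ref{sum}) says that, for every linear form $\eta$ on $\hat F_v$ with $\eta(v)=0$,
\begin{equation}\label{roots}
\pm\sqrt{Q_0(v)}\;Q_0^*(\eta)\ \pm\sqrt{Q_1(v)}\;Q_1^*(\eta)-\sqrt{Q(v)}\;Q^*(\eta)=0 ,
\end{equation}
with signs fixed by the type. We take $\eta=|v|^2\la\zeta,\cdot\ra-\la\zeta,v\ra\la v,\cdot\ra$, where $\zeta$ is a vector field near $x$ with $0\ne\zeta(x)\in F_v$.

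Near the given orbit point, $Y$ lies in the manifold $\{w=\pm Cv/|Cv|\}$, which has coordinates $(v,y)$. The left side of (\ref{roots}) is a smooth function of $(v,y)$, and by density it vanishes on $Y$. A section of $F$ defines a vector field on this manifold, which moves $v$ vertically and fixes $x$ and $y$. By (\ref{pE}), this field lies in $\tau$ at a dense set of points of $Y$. It therefore preserves the ideal of smooth functions vanishing on $Y$.

Apply such fields repeatedly and use Lemma \ref{frob}. For fixed $x,y$, we find that the left side of (\ref{roots}) vanishes to infinite order at $v$ along the unit sphere of $\hat F_v$. It is an analytic homogeneous function there. So (\ref{roots}) holds identically for $v$ in an open cone of the fixed vector space $\hat F_v$.

The coefficients of the three square roots in (\ref{roots}) are nonzero polynomials in $v$. Moving the last term to the right and squaring, we see that $Q_0Q_1$ is the square of a rational function. A definite quadratic form in $d+1\ge2$ variables is irreducible over $\R$. So $Q_1$ is proportional to $Q_0$, and then (\ref{roots}) shows in the same way that $Q$ is too.

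It follows that $G_0=G_1=G$, whence $R=m_t\cdot1$ by Lemma \ref{ident}(i). It also follows that $B$ multiplies all lengths in $C\hat F_v=\hat F_w$ by $|m_t|$. The last formula in (\ref{rho}) now gives
$$|e(m(s,t))|=|e(t)|\qquad\mbox{for all }e\in E,$$
and this remains true when $s$ and $t$ vary slightly. Differentiation in $s$ gives $\la e,e'\ra(m)=0$. Differentiation in $t$ then gives $\la e,e'\ra(t)=0$.

The final vectors of good segments are dense, so $\la e,e'\ra=0$ on all of $O_d$. Since $E$ is isotropic, $\la e',f\ra=0$ for all $e,f\in E$. On $O_d'$ the values $f(0)$ span $F_v$, which contains $e'(0)$. Hence $e'=0$ on $O'_d$, and by continuity on $O_d$. Together with Lemma \ref{frob}, this proves the theorem. \qed

\begin{lem}\label{closing}
If $v\in O_d$ is recurrent, then $\hat F_v=\hat F_{v'}$ for some $v'\in O_d$ at the same point whose geodesic is closed.
\end{lem}

\pf Use normal coordinates at $\pi v$, and let $\Pi$ be the orthogonal projection onto $\hat F_v$. Near $(v,v)$ define $\Delta(v_1,v_2)=\Pi(\pi v_2-\pi v_1)$. On $\Z$, which has dimension $2n+d$, the map $\Delta$ is a submersion at $(v,v)$ by (\ref{tau}). So its zero set in $\Z$ is a manifold of dimension $2n-1$, and it contains the diagonal. Consequently,
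\begin{equation}\label{zero}
(v_1,v_2)\in Y\mbox{ near }(v,v),\quad \Delta(v_1,v_2)=0\quad\Longrightarrow\quad v_1=v_2 .
\end{equation}

Let $\varphi_{T_k}v\to v$ with $T_k\to\infty$. For $\xi\in\hat F_v$ with $|\xi|\le r$, put
$$L_\xi=|T_kv+\xi|,\qquad v_\xi=(T_kv+\xi)/L_\xi,\qquad w_\xi=\varphi_{L_\xi}v_\xi .$$
For large $k$ we have $\hat F_{v_\xi}=\hat F_v$. By Theorem \ref{flats}, the Jacobi fields obtained by varying $\xi$ are $t/L_\xi$ times parallel fields. So the differential of $\xi\mapsto\pi w_\xi$ is an isometry onto $\hat F_{w_\xi}$. The vertical part of the differential of $\xi\mapsto w_\xi$ has norm at most $1/L_\xi$.

Thus, for a small fixed $r$ and all large $k$, the vectors $v_\xi$ and $w_\xi$ stay close to $v$. By continuity of $\hat F$, the differential of $\xi\mapsto\Delta(v_\xi,w_\xi)$ then has an inverse of norm at most $2$. So the image of this map contains the open ball of radius $r/2$ about its value at $0$. That value tends to $0$ as $k\to\infty$, so the map has a zero $\xi$. By (\ref{zero}), $w_\xi=v_\xi$, and we take $v'=v_\xi$. \qed

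\noindent{\bf Proof of Theorem \ref{main}.} Let $\M$ be secure, and suppose that $O_d\ne\emptyset$. By Poincar\'e recurrence and Fubini's theorem, there is a point $x$ at which the recurrent vectors of $O_d$ have positive measure in the unit sphere. By Lemma \ref{closing}, each of them lies in a space $\hat F_{v'}$, where $v'$ is the direction of a closed geodesic through $x$. By Lemma \ref{finite} there are only countably many such spaces. They have dimension $d+1$, so $d=n-1$.

Hence $O_{n-1}$ is dense in $S\M$. Along its geodesics every parallel field is a Jacobi field, by Theorem \ref{flats}. So the curvature vanishes identically. A complete flat manifold of finite volume is compact, since complete noncompact manifolds of nonnegative Ricci curvature have infinite volume \cite{Ya}.

The converse is well known \cite{GS}; we recall the argument. By Bieberbach's theorem, a compact flat manifold is finitely covered by a flat torus. In the torus, the segments joining two given points have at most $2^n$ different midpoints. So the segments from $x$ to $y$ in $\M$ have finitely many midpoints. Each of them contains a segment from $x$ to $y$ with neither point in its interior. The midpoints other than $x$ and $y$ therefore form a blocking set. \qed

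\section{Applications}\label{appl}

\noindent{\bf (a) Some examples.}
(1) In the round projective space, two distinct points lie on exactly one closed geodesic, and two punctures separate them along it. So all pairs of distinct points are secure. The pair given by Theorem \ref{main} may thus have to lie on the diagonal.

\smallskip
(2) Let $\M$ be the product of a round $2$--sphere and a circle. If the projections of $x$ and $y$ to the sphere are neither equal nor antipodal, then all segments from $x$ to $y$ lie in one flat torus, and the pair is secure. The conclusion of Theorem \ref{flats} holds on a dense open set, with $d=1$. The manifold is not secure because it has too many closed geodesics through each point. This is the situation excluded by Lemmas \ref{closing} and \ref{finite}.

\smallskip
(3) In hyperbolic space two points are joined by at most one segment, so the space is secure. Hence Theorem \ref{main} fails for infinite volume.

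\bigskip
\noindent{\bf (b) Trajectories of Lagrangian systems.}
Let $\M$ be compact and let $V:\M\to\R$ be a smooth potential. Consider the solutions of
\begin{equation}\label{lag}
\nabla_{\dot x}\dot x=-\nabla V(x),\qquad \tfrac12\la\dot x,\dot x\ra+V(x)=k .
\end{equation}
For $k>\max V$ they are, up to parametrization, the geodesics of the Jacobi metric $(k-V)\la\cdot,\cdot\ra$.

\begin{cor}
Assume that $V$ is not constant. Then, for every $k>\max V$ with at most one exception, there are two points, possibly equal, with the following property. For each finite set $S$ containing neither of them, they are joined by infinitely many geometrically distinct trajectories of (\ref{lag}) which avoid $S$. If $\M$ is flat, there is no exceptional energy.
\end{cor}

\pf By Theorem \ref{main}, the conclusion can fail only if the Jacobi metric is flat. Two conformal flat metrics on a compact manifold differ by a constant factor. Indeed, the equation for the scalar curvature makes the logarithm of the factor harmonic if $n=2$, and a positive power of it harmonic if $n\ge3$. So two exceptional energies $k_1\ne k_2$ would make $(k_1-V)/(k_2-V)$ constant. On a flat manifold, one exceptional energy would make $k-V$ constant. In both cases $V$ would be constant. \qed

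\end{document}
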